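\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\renewcommand{\r}{\mathfrak{r}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Herm}{\mathrm{Herm}_0}

\begin{document}

\title[An adjunction inequality for torsion cycles]{On the adjunction inequality for projective planes, Klein bottles and pinwheels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed smooth 4-manifold with $H_1(X;\Z)=0$, $b^+(X)>1$ and a nonzero Seiberg-Witten invariant. We show that a projective plane in $X$ has normal Euler number at most $2$, and that a Klein bottle has normal Euler number at most $4$. These are the Whitney-Massey bounds for the 4-sphere, and they do not depend on $X$. For every $p\geq 2$ we prove a corresponding sharp bound on the framing of a disk attached to a circle with degree $p$. In particular, there are rational homology balls that embed in no such $X$. The proof combines a rational blowup with a restriction on the edges of the polytope of basic classes, which comes from the nonabelian monopole equations of He, Li and Wang.
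\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries and motivation}
Jabuka and Mark \cite{JM} computed the Floer homology of $\Sigma_g\times S^1$ in order to understand what happens to the invariants of a 4-manifold when the neighborhood of a surface is cut out and replaced. For orientable surfaces the subject rests on the adjunction inequality \cite{KMthom,FSimm}. If $b^+(X)>1$ and $X$ has a nonzero Seiberg-Witten invariant, then the self-intersection of an orientable surface in $X$ is bounded above in terms of its genus alone. The reason is local: a neighborhood of an offending surface has vanishing relative invariant.

We ask whether there is such a bound for a cycle that exists only modulo $p$. The simplest examples are the projective plane, the Klein bottle, and the \emph{pinwheel} obtained by attaching a disk to a circle by a map of degree $p$. Here the local reason is missing. A neighborhood of a pinwheel is a rational homology ball, and its relative invariant is nonzero whatever the framing of the disk. In fact every rational homology ball $N$ lies in a closed manifold with nonzero invariants, namely the connected sum of a $K3$ surface with the double of $N$ \cite{KMT}.

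That example has torsion in its first homology. We show that when the first homology vanishes, there is a sharp adjunction inequality after all.

\subsection{Statement of results}
All manifolds and embeddings are smooth, and embeddings of codimension zero preserve orientation. Call a closed connected oriented 4-manifold $X$ \emph{admissible} if $H_1(X;\Z)=0$, $b^+(X)>1$, and the Seiberg-Witten invariant of $X$ is not identically zero. By Taubes' theorem \cite{Taubes}, every simply connected symplectic 4-manifold with $b^+>1$ is admissible. For a closed nonorientable surface $F\subset X$, write $h(F)=2-\chi(F)$ for its genus and $e(F)\in\Z$ for its normal Euler number.

\begin{theorem}\label{surfthm}
Let $F$ be a projective plane or a Klein bottle in an admissible 4-manifold $X$. Then
\[
e(F)\leq 2h(F).
\]
If equality holds, then $[F]=0$ in $H_2(X;\Z/2)$.
\end{theorem}

The bound is attained inside any 4-ball. For a $K3$ surface we obtain the best bound in each homology class.

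\begin{corollary}\label{k3cor}
Let $h\in\{1,2\}$, and let $\xi\in H_2(K3;\Z/2)$ have an integral lift $A$. The largest normal Euler number of a nonorientable surface of genus $h$ representing $\xi$ is $2h$ if $\xi=0$, is $2h-2$ if $A^2\equiv 2\pmod 4$, and is $2h-4$ otherwise.
\end{corollary}

To state the result for pinwheels, fix $p\geq2$. Let $\kappa_p\subset S^3$ be the closure of the braid $\sigma_1\cdots\sigma_{p-1}$, that is, the $(p,1)$ torus knot. Let $B(p,m)$ be the 4-manifold whose Kirby diagram consists of the braid axis with a dot and $\kappa_p$ with framing $m$. It is a rational homology ball with fundamental group $\Z/p$. For example, $B(p,p-1)$ is the ball used in the rational blowdown \cite{FSrbd}, and $B(2,m)$ is the disk bundle over $\mathbb{RP}^2$ with Euler number $m-2$.

\begin{theorem}\label{pinthm}
The ball $B(p,m)$ embeds in some admissible 4-manifold if and only if $m\leq 2p$.
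\end{theorem}

\begin{corollary}\label{knotcor}
Let $N$ be given by a dotted circle and a knot $\kappa$ with framing $m$ that links it $p\geq 2$ times algebraically. Suppose $\kappa$ can be turned into $\kappa_p$, in the complement of the dotted circle, by changing $d$ positive crossings and any number of negative crossings. If $N$ embeds in an admissible 4-manifold, then $m\leq 2p+4d$.
\end{corollary}

Some such $d$ exists for every $\kappa$, so the framing is always bounded above.

The hypothesis $b^+>1$ is needed, since $S^2\times S^2$ contains spheres, and hence projective planes, with arbitrarily large normal Euler number. We expect Theorem \ref{surfthm} to hold in every genus, but we have not proved it for $h\geq3$. What is missing there is the second filling constructed in section \ref{fillsec}.

The global input for these results is the following restriction on basic classes.

\begin{theorem}\label{edgethm}
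Let $K$ and $K'=K-2\delta$ be distinct basic classes of an admissible 4-manifold. Suppose that $(K,K')$ and $(K',K)$ are the only ordered pairs of basic classes with sum $K+K'$. Then $\delta^2\geq-1$.
\end{theorem}

We replace the neighborhood of an offending cycle by a negative definite manifold with the same boundary. The convex hull of the basic classes of the resulting closed manifold then has an edge that violates Theorem \ref{edgethm}.

\subsection{Comparison to earlier work}
Massey \cite{Massey} proved Whitney's conjecture that $|e|\leq 2h$ for surfaces in $S^4$. His method, the $G$-signature theorem, gives bounds in other 4-manifolds as well, but they grow with the Betti numbers. Bounds without this defect were known for definite manifolds, from Lawson's work on projective planes \cite{Lawson} and from Levine, Ruberman and Strle \cite{LRS}. The latter prove $e\leq 2h$ in all genera when $X$ is negative definite and $H_1(X;\Z)=0$. Nakamura \cite{Nakamura} proved an adjunction inequality for nonorientable surfaces whose orientation character extends over $X$, which cannot happen in our setting. We know of no earlier bound independent of $X$ for indefinite simply connected manifolds.

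He, Li and Wang \cite{HLW} recently proved the simple type conjecture using a circle action on the moduli space of $SU(2)\times U(1)$ monopoles with two spinors. We use their theorem, and we prove Theorem \ref{edgethm} by applying equations of the same kind to two different spin$^c$ structures. The credit for the equations is theirs; we supply the analysis in the form we need. Extracting relations from a circle action on nonabelian monopoles goes back to Pidstrigach and Tyurin \cite{PT} and to Feehan and Leness \cite{FL}. Our perturbations are a variant of Kronheimer's \cite{Kr}, and the small coupling constant in Lemma \ref{nored} is as in Zentner \cite{Zentner}. The replacement in section \ref{mainsec} is the inverse of a rational blowdown \cite{FSrbd}.

\subsection{Organization}
Section \ref{backsec} collects what we need from Floer theory. Section \ref{techsec} proves Theorem \ref{edgethm}. Section \ref{mainsec} deduces the other results, and uses only the statement of that theorem.

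\section{Floer homology and gluing}\label{backsec}

Let $X$ be closed with $b^+(X)>1$. The Seiberg-Witten moduli space $M(\s)$ of a spin$^c$ structure $\s$ has dimension $d(\s)=\frac14(c_1(\s)^2-2\chi-3\sigma)$, and $SW(\s)=\langle U^{d(\s)/2},[M(\s)]\rangle$. We call $\s$ and $c_1(\s)$ \emph{basic} if $SW(\s)\neq0$. There are finitely many basic classes. When $H_1(X;\Z)=0$, the class $c_1(\s)$ determines $\s$, and the space $\B^*(\s)$ of irreducible configurations modulo gauge has the homotopy type of $\mathbb{CP}^\infty$. In that case $[M(\s)]\in H_*(\B^*(\s);\Q)$ is nonzero exactly when $\s$ is basic.

\begin{theorem}[{He-Li-Wang \cite[Corollary 1.3]{HLW}}]\label{simple}
If $b^+(X)>1$ and $\s$ is basic, then $d(\s)=0$.
\end{theorem}

We use monopole Floer homology \cite{KM} with rational coefficients. Say that a 3-manifold $Y$ \emph{has no reduced homology} if $p_*:\widehat{HM}(Y,\mathfrak t)\to\overline{HM}(Y,\mathfrak t)$ is injective for each torsion spin$^c$ structure $\mathfrak t$.

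\begin{lemma}\label{lspace}
Let $N$ be $B(p,m)$, or a disk bundle over the Klein bottle with oriented total space. Then $\partial N$ has no reduced homology.
\end{lemma}

\begin{proof}
In both cases $\partial N$ is an integral surgery $Y_m$ on a knot $\kappa$ in a connected sum $Y_\infty$ of copies of $S^1\times S^2$, and $\kappa$ has infinite order in homology. We first show that $\dim\widehat{HF}(Y_m;\Z/2)$ does not depend on $m$. Let $\eta$ be the $m$-framed parallel of $\kappa$. There is an exact triangle relating the groups $\widehat{HF}$ of $Y_\infty$, $Y_m$ and $Y_{m+1}$, with Novikov coefficients twisted by $\eta$ \cite{AP}. The group for $Y_\infty$ vanishes, because $\eta$ has nonzero intersection with a sphere \cite{Ni}. The other two are untwisted, because $\eta$ is torsion in $Y_m$ and $Y_{m+1}$. This proves the claim.

The boundary of $B(p,p)$ is $L(p,1)\#-L(p,1)$. So for pinwheels the dimension is $p^2=|H_1(Y_m)|$.

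For the Klein bottle, the circle bundle with Euler number zero bounds the plumbing on the graph $\tilde D_4$ with all weights $-2$. Deleting a leaf, or changing its weight to $-1$, gives a spherical manifold with $|H_1|=4$. By the usual exact triangle the dimension is at most $8$. On the other hand, $b_1(Y_m)=1$ and there are four torsion spin$^c$ structures, each contributing at least $2$.

Thus in each torsion spin$^c$ structure the dimension of $\widehat{HF}$ equals the rank of $HF^\infty$, over $\Z/2$ and therefore over $\Q$. Hence $HF^-$ is a free $\Q[U]$-module and injects into $HF^\infty$. The isomorphism of Kutluhan, Lee and Taubes \cite{KLT} identifies this map with $p_*$.
\end{proof}

By a \emph{definite filling} of $Y$ we mean a compact connected $W$ with $\partial W=Y$ such that the intersection form on $H_2(W;\Q)$ is negative definite (possibly of rank zero) and $H^1(W;\Z)\to H^1(Y;\Z)$ is an isomorphism. A spin$^c$ structure $\r$ on $W$ is torsion on $Y$, and we set
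\[
w(\r)=c_1(\r)^2+b_2(W).
\]
Suppose $\partial Z=-Y$ and $\z$ is a spin$^c$ structure on $Z$ that agrees with $\r$ on $Y$. By the condition on $H^1$, there is a unique spin$^c$ structure $\z\cup\r$ on $Z\cup W$ with these restrictions.

\begin{proposition}\label{glue}
Let $Y$ be connected, with $b_1(Y)\leq1$ and no reduced homology. Let $Z$ be connected, with $\partial Z=-Y$ and $b^+(Z)>1$. Let $\r_1,\r_2$ be spin$^c$ structures on definite fillings $W_1,W_2$ that agree with $\z$ on $Y$. If $\z\cup\r_1$ is basic and $w(\r_2)\geq w(\r_1)$, then $\z\cup\r_2$ is basic and $w(\r_2)=w(\r_1)$.
\end{proposition}

\begin{proof}
Let $x_i\in\widehat{HM}(Y)$ be the relative invariant of $(W_i,\r_i)$. If $b_1(Y)=0$ then $p_*x_i\neq0$, because a negative definite cobordism with $b_1=0$ between rational homology spheres induces an isomorphism on $\overline{HM}$ \cite[\S39.1]{KM}. If $b_1(Y)=1$, we reach the same conclusion by first attaching a 2-handle to $W_i$ along a generator of $H_1(Y;\Q)$.

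The number $k=\frac18(w(\r_2)-w(\r_1))\geq0$ is the index of a Dirac operator on $W_2\cup-W_1$, so it is an integer. The classes $x_1$ and $U^kx_2$ have the same degree. In a torsion spin$^c$ structure, $\overline{HM}(Y)$ has dimension at most one in each degree and $U$ is invertible on it \cite[\S35]{KM}. Since $p_*$ is injective, $x_1$ is a nonzero multiple of $U^kx_2$.

By the composition law \cite[\S\S3.5, 3.6]{KM}, the pair $(Z,\z)$ defines a linear functional on $\widehat{HM}(Y)$ whose value on $U^nx_i$ is $\pm\langle U^n,[M(\z\cup\r_i)]\rangle$. So $\z\cup\r_2$ is basic, and $d(\z\cup\r_2)=d(\z\cup\r_1)+2k$. Theorem \ref{simple} gives $k=0$.
\end{proof}

\section{Preliminary Technicalities}\label{techsec}

In this section we prove Theorem \ref{edgethm}. Suppose that $\delta^2\leq-2$. Let $\s$ be the spin$^c$ structure with $c_1(\s)=K$, so that $\s-\delta$ corresponds to $K'$. By Theorem \ref{simple} we have $K\cdot\delta=\delta^2$, and the Dirac operator of $\s+\xi$ has real index
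\begin{equation}\label{dirac}
1+b^++\xi^2+K\cdot\xi\qquad(\xi\in H^2(X;\Z)).
\end{equation}
Let $k\geq1$ be the divisibility of $\delta$. Infinitely many $\lambda\in H^2(X;\Z)$ satisfy $\lambda\cdot\delta=k$. Fix one that is not the difference of two basic spin$^c$ structures. Since $\delta^2\leq-2$ and $\delta^2\leq-k^2$, we have
\begin{equation}\label{rdef}
r:=-\delta^2-\lambda\cdot\delta\geq1.
\end{equation}
We will construct a compact space of virtual dimension $2r$ with a circle action, in which only one fixed locus contributes to the localization formula.

\subsection{Digression on linear algebra}
Let $S$ and $E$ be two-dimensional Hermitian spaces, and write $\Herm$ for traceless Hermitian endomorphisms. For $\psi\in S\otimes E$, let $\mu(\psi)$ be the orthogonal projection of $\psi\psi^*$ to $\Herm(S)\otimes\Herm(E)$. Let $q(\psi)\in\Herm(S)$ be the traceless part of $\mathrm{tr}_E(\psi\psi^*)$.

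\begin{lemma}\label{proper}
There is $c>0$ such that all $\Psi=(\psi_1,\psi_2)$ satisfy
\[
|\mu(\psi_1)+\mu(\psi_2)|^2+|q(\psi_2)|^2\geq c|\Psi|^4.
\]
In particular $|\mu(\psi)|^2\geq c|\psi|^4$.
\end{lemma}

\begin{proof}
By homogeneity it is enough to show that $\Psi=0$ when the left side vanishes. Let $J$ be the tensor product of quaternionic structures on $S$ and $E$. Conjugation by a quaternionic structure acts as $-1$ on $\Herm$, so
\[
\tfrac12\big(\psi_1\psi_1^*+(J\psi_1)(J\psi_1)^*\big)=\tfrac14|\psi_1|^2+\mu(\psi_1).
\]
The two partial traces of $\psi_2\psi_2^*$ have the same eigenvalues. Hence $q(\psi_2)=0$ gives $\psi_2\psi_2^*=\frac14|\psi_2|^2+\mu(\psi_2)$. Adding, we find that the scalar $\frac14|\Psi|^2$ has rank at most $3$ on a four-dimensional space.
\end{proof}

\subsection{The equations}
Fix a metric on $X$ and a spin$^c$ connection for $\s$, with spinor bundles $S^\pm$ and Clifford multiplication $\rho$. Let $\Lambda$ and $\Delta$ be Hermitian line bundles with Chern classes $\lambda$ and $-\delta-\lambda$, and fix a smooth connection on $\Delta$. For $\ell\geq0$ let $E_\ell$ be the Hermitian bundle of rank two with determinant $\Delta$ and $c_2=-\ell$.

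A \emph{configuration at level $\ell$} is a quadruple $x=(A,b,\psi_1,\psi_2)$ of class $L^6_1$. Here $A$ is a unitary connection on $E_\ell$ inducing the fixed one on $\Delta$, and $b$ is a unitary connection on $\Lambda$. The spinors $\psi_1$ and $\psi_2$ are sections of $S^+\otimes E_\ell$ and $S^+\otimes E_\ell\otimes\Lambda$. The gauge group consists of the $L^6_2$ sections of $SU(E_\ell)\times U(1)$. It acts freely on the configurations in which neither spinor is identically zero, and we write $\B_\ell$ for the quotient of these, a Banach manifold. The circle $T$ acts by scalar multiplication on $\psi_1$.

For $\tau>0$ and a smooth section $\eta$ of $\Herm(S^+)$, set
\[
\Phi(x)=\big(\rho(F_A^{+})_0-\mu(\psi_1)-\mu(\psi_2),\ \ \rho(F_b^+)-\tau q(\psi_2)-\eta,\ \ D_A\psi_1,\ \ D_{A,b}\psi_2\big),
\]
where the subscript $0$ denotes the part that is traceless on $E_\ell$. This is an $L^6$ section of
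\[
\mathbf W=\big(\Herm(S^+)\otimes\Herm(E_\ell)\big)\oplus\Herm(S^+)\oplus(S^-\otimes E_\ell)\oplus(S^-\otimes E_\ell\otimes\Lambda).
\]
Thus $\Phi$ defines a $T$-equivariant Fredholm section of a Banach bundle over $\B_\ell$. Its determinant line is orientable, because this is so for the anti-self-duality operator \cite{Don} and the Dirac operators are complex.

Since $E_0\cong\C\oplus\Delta$, the two connections contribute $-2(\delta+\lambda)^2-4(1+b^+)$ to the index at level $0$. The spinors contribute the sum of \eqref{dirac} over $\xi=0,\,-\delta-\lambda,\,\lambda,\,-\delta$, which is $4(1+b^+)+2\lambda\cdot\delta+2\lambda^2$. Lowering $c_2$ by one changes these two contributions by $-8$ and $+4$. Hence
\begin{equation}\label{index}
\text{the index at level $\ell$ is } 2r-4\ell.
\end{equation}

\begin{lemma}\label{pert}
There is a separable Banach space $\P$, on which $T$ acts with weights $0$ and $\pm2$, and for each $\varphi\in\P$ and each configuration $x$ at any level there is $\pi_\varphi(x)\in L^6(\mathbf W)$, with the following properties.
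\begin{enumerate}
\item The map $\pi$ is linear in $\varphi$ and equivariant for the gauge group and $T$. It is smooth, with compact derivative in $x$.
\item We have $\|\pi_\varphi(x)\|_{L^6}\leq C\|\varphi\|$, and $\pi_\varphi(x)=0$ if either spinor is identically zero.
\item If neither spinor is identically zero, then $\varphi\mapsto\pi_\varphi(x)$ has a bounded right inverse, depending smoothly and equivariantly on $x$.
\item Suppose $\varphi_i\to\varphi$, and $x_i\to x$ locally uniformly off a finite set, under bundle isomorphisms defined there. Then $\pi_{\varphi_i}(x_i)\to\pi_\varphi(x)$ in $L^6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\hat\psi=\psi/(1+|\psi|^2)^{1/2}$. For almost every $(z,y,y')\in X^3$ there are unique shortest geodesics from $y$ and from $y'$ to $z$. Parallel transport in $E$ and $E\otimes\Lambda$ along them turns $\hat\psi_1(y)$ and $\hat\psi_2(y')$ into elements
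\[
\kappa_1\in S_y^+\otimes E_z,\qquad\kappa_2\in S^+_{y'}\otimes(E\otimes\Lambda)_z.
\]
Using $E\cong\bar E\otimes\Delta$, contraction with $\kappa_1$ and $\bar\kappa_1$ defines a linear map
\[
H:=(S_y^+)^*\oplus(S^+_y\otimes\Delta_z)\longrightarrow E_z.
\]
It is onto if $\psi_1(y)\neq0$, and then so is the induced map $H\otimes\bar H\to\mathrm{End}(E_z)$. Applying these endomorphisms to $\kappa_2$ gives a map $H\otimes\bar H\otimes(S^+_{y'})^*\to(E\otimes\Lambda)_z$, which is onto if also $\psi_2(y')\neq0$.

Now tensor with $\Herm(S_z^+)$ or $S_z^-$, project $\mathrm{End}(E_z)$ to $\Herm(E_z)$, and use the identity on the second summand of $\mathbf W$. We obtain uniformly bounded real linear maps
\[
\Theta_x(z,y,y'):\mathbf H_{(z,y,y')}\to\mathbf W_z,
\]
where $\mathbf H$ is a Euclidean bundle over $X^3$ independent of $x$ and $\ell$. They are gauge equivariant. They are $T$-equivariant if $T$ acts on the two summands of $H$ with weights $-1$ and $1$, and with an additional weight $1$ on the summand $S^-_z\otimes H$ of $\mathbf H$. The weights on $\mathbf H$ are then $0$ and $\pm2$. Set $\P=L^6(X^3;\mathbf H)$ and
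\[
\pi_\varphi(x)(z)=\nu(x)\int_{X\times X}\Theta_x\varphi\,dy\,dy',\qquad \nu(x)=\|\hat\psi_1\|^2_{L^2}\|\hat\psi_2\|_{L^2}^2.
\]

The map $x\mapsto\Theta_x$ is smooth from $C^0$ to $L^\infty$, and $L^6_1\to C^0$ is compact. This gives (1), and (2) is clear. In the situation of (3), the endomorphism $G(z)=\int\Theta_x\Theta_x^*\,dy\,dy'$ is positive definite uniformly in $z$, and $\nu(x)^{-1}\Theta_x^*G^{-1}$ is a right inverse. Almost all of the geodesics miss a given finite set, so (4) follows by dominated convergence.
\end{proof}

We study the equation $\Phi(x)=\pi_\varphi(x)$. Let $x$ be a solution, write $\Psi=(\psi_1,\psi_2)$ and $\pi=\pi_\varphi(x)$, and let $s$ be $0$ or $4$. Pair the Weitzenb\"ock formula with $|\Psi|^{2s}\Psi$ and substitute the curvature equations. This gives
\begin{multline*}
\int|\Psi|^{2s}\big(|\nabla\Psi|^2+|\mu(\psi_1)+\mu(\psi_2)|^2+\tau|q(\psi_2)|^2\big)\\
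\leq C\int|\Psi|^{2s}\big(|\pi||\nabla\Psi|+(1+|\pi|)|\Psi|^2\big),
\end{multline*}
with $C$ independent of $\tau$ and $\ell$. By Lemma \ref{proper},
\begin{equation}\label{apriori}
\int|\Psi|^{2s}\big(|\nabla\Psi|^2+|\Psi|^4\big)\leq C'\int|\Psi|^{2s}(1+|\pi|^2).
\end{equation}
The constant $C'$ is independent of $\ell$. For solutions with $\psi_1=0$ it is also independent of $\tau$, by the last statement of that lemma.

\begin{lemma}\label{nored}
One can choose $\eta$ and $\tau$ so that, for all $\varphi$ and $\ell$, no solution has an identically zero spinor.
\end{lemma}

\begin{proof}
Such a solution has $\pi=0$. Identify $\Herm(S^+)$ with the imaginary self-dual forms. The harmonic part of $\rho(F_b^+)-\eta$ does not depend on $b$, and we choose $\eta$ to make it nonzero. This excludes $\psi_2=0$. If $\psi_1=0$, then \eqref{apriori} bounds $\|\psi_2\|_{L^2}$ independently of $\tau$. The harmonic part of $\tau q(\psi_2)$ is then $O(\tau)$, which is impossible for small $\tau$.
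\end{proof}

Fix such $\eta$ and $\tau$, and let
\[
\N_\ell=\{([x],\varphi)\in\B_\ell\times\P:\Phi(x)=\pi_\varphi(x)\},\qquad\N=\coprod_{\ell\geq0}\N_\ell.
\]
By Lemma \ref{pert}(3), $\N_\ell$ is an affine bundle over $\B_\ell$. The projection $f:\N\to\P$ is Fredholm on each level, with index \eqref{index}.

\subsection{Compactness}
We give $\N$ a version of the Uhlenbeck topology that forgets the bubble points. Let $x$ and $x'$ be configurations at levels $\ell$ and $\ell'$. Consider pairs $\mathbf g=(g,g_\Lambda)$, where $g_\Lambda$ is a gauge transformation of $\Lambda$ and $g$ is an $L^2_1$ section of $\mathrm{Hom}(E_\ell,E_{\ell'})$. We require that each value of $g$ be a number $|g|\in[0,1]$ times a unitary isomorphism of determinant one. Define
\[
\mathrm{dist}(x,x')=\inf_{\mathbf g}\big(\|\nabla g\|+\|\nabla g_\Lambda\|+\|1-|g|\|+\|\mathbf g\Psi-\Psi'\|+\|\Psi-\mathbf g^*\Psi'\|\big).
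\]
All norms are in $L^2$, and $\nabla$ uses the connections of both $x$ and $x'$.

Taking adjoints and composing show that this is symmetric and satisfies the triangle inequality. If the distance is zero, a minimizing sequence subconverges to a parallel isomorphism identifying $x$ with $x'$. So we have a $T$-invariant metric on $\coprod\B_\ell$, and we give $\N$ the resulting topology.

\begin{proposition}\label{compact}
The map $f:\N\to\P$ is proper, and only finitely many levels occur over a bounded set. For each $\ell_0$ the union of the levels $\ell\geq\ell_0$ is closed. The topology induced on each $\N_\ell$ is its manifold topology.
\end{proposition}

\begin{proof}
Let $(x_i,\varphi_i)$ be solutions with $\varphi_i$ bounded. By \eqref{apriori} and H\"older's inequality, $\Psi_i$ is bounded in $L^{12}$ and $\nabla\Psi_i$ is bounded in $L^2$. So the self-dual curvatures are bounded in $L^6$. Since $c_2\leq0$, the Chern-Weil formula bounds both the level and the $L^2$ norm of the curvature.

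Assume now that $\varphi_i\to\varphi$ and that the level is a constant $\ell$. We apply Uhlenbeck's compactness and removable singularity theorems \cite{U1,U2}; see \cite[\S3]{Kr} for their use with nonlocal perturbations. After passing to a subsequence, there are a finite set $\Sigma$, an $L^6_1$ connection $A$ on some $E_{\ell'}$, and bundle isomorphisms off $\Sigma$ under which $A_i\to A$ weakly in $L^6_{1,loc}(X\setminus\Sigma)$. The self-dual curvature does not concentrate, so $\ell'\geq\ell$, and $\Sigma$ is empty if $\ell'=\ell$. After gauge transformations, $b_i$ subconverges weakly in $L^6_1$ on all of $X$. By the Dirac equation, $\Psi_i$ subconverges weakly in $L^6_{1,loc}(X\setminus\Sigma)$.

The convergence is locally uniform off $\Sigma$, so by Lemma \ref{pert}(4) the limit $x$ solves $\Phi(x)=\pi_\varphi(x)$ there. Its spinor lies in $L^2_1(X)$ and has $D\Psi\in L^6$, so it lies in $L^6_1(X)$. By Lemma \ref{nored}, $([x],\varphi)\in\N_{\ell'}$.

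Multiply the isomorphisms by a cutoff function that vanishes near $\Sigma$ and equals $1$ outside an $\varepsilon$-neighborhood of it. The gradient of this function has $L^2$ norm $O(\varepsilon)$, and we conclude that $\mathrm{dist}(x_i,x)\to0$. If $\ell'=\ell$, then elliptic estimates in Coulomb gauge relative to $x$ give strong convergence in $L^6_1$. All the assertions follow.
\end{proof}

\subsection{Fixed points}
Suppose $[x]\in\B_\ell$ is fixed by $T$. The action of a generic $t\in T$ is undone by a parallel gauge transformation, whose eigenvalues on $E_\ell$ are $t^{\pm1}$. So $A$ preserves a splitting $E_\ell=L\oplus L'$, the spinor $\psi_1$ takes values in $L$, and $\psi_2$ takes values either in $L'\otimes\Lambda$ (type I) or in $L\otimes\Lambda$ (type II). Conversely, every such configuration is fixed, and $T$ acts with weights $\pm2$ in the normal directions.

Write $\xi=c_1(L)$. Then
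\begin{equation}\label{level}
\ell=\xi\cdot(\xi+\delta+\lambda).
\end{equation}
The components of the fixed set are indexed by $\beta=(\xi,\text{type})$ with $\ell\geq0$. They are
\[
\B_\beta=\B^*(\s_1)\times\B^*(\s_2),\qquad\s_1=\s+\xi,\qquad\s_2=\begin{cases}\s-\delta-\xi&\text{in type I,}\\ \s+\xi+\lambda&\text{in type II.}\end{cases}
\]
Let $\N_\beta$ be the part of $\N^T$ over $\B_\beta$. By Lemma \ref{pert}(3) it is an affine bundle over $\B_\beta$, so the two are homotopy equivalent. The Fredholm map $f_\beta:\N_\beta\to\P^T$ is proper, because abelian connections do not bubble. The curvature bound shows that only finitely many $\beta$ occur over a bounded set. Thus $\N^T$ is the topological disjoint union of the $\N_\beta$.

A regular fiber of $f_\beta$ is a compact oriented manifold. We write $\deg f_\beta\in H_*(\N_\beta;\Q)=H_*(\B_\beta;\Q)$ for its class.

\begin{lemma}\label{degree}
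For $\beta_0=(0,\mathrm I)$ the map $f_{\beta_0}$ has index zero and degree $\pm SW(\s)SW(\s-\delta)\neq0$. For every other $\beta$ we have $\deg f_\beta=0$.
\end{lemma}

\begin{proof}
Let $a_1,a_2$ be the connections on the line bundles containing $\psi_1,\psi_2$. On $\B_\beta$ the equation $\Phi=0$ consists of the two Dirac equations and
\[
\mathsf C^{-1}\begin{pmatrix}\rho(F^+_{a_1})\\ \rho(F^+_{a_2})\end{pmatrix}=\begin{pmatrix}q(\psi_1)+\eta_1\\q(\psi_2)+\eta_2\end{pmatrix},\qquad\mathsf C=\frac12\begin{pmatrix}1&\mp1\\ \mp1&1+2\tau\end{pmatrix}.
\]
Here $\eta_1,\eta_2$ are fixed, and the sign depends on the type. Deform $\mathsf C$ to the identity through positive definite matrices, and deform the $\eta_i$ to generic forms. The estimate \eqref{apriori} holds along the way, so the solutions form a compact set.

A solution with $\psi_i=0$ can exist only if $\eta_i$ has the same harmonic part as the $i$th entry on the left. This is a condition of codimension $b^+\geq2$ on the parameters, so the path can avoid it after the initial time. At the initial time Lemma \ref{nored} applies. At the end of the path we have two independent Seiberg-Witten equations. Hence $\deg f_\beta=\pm[M(\s_1)]\times[M(\s_2)]$, which vanishes unless both $\s_1$ and $\s_2$ are basic.

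In type II they are not both basic, by the choice of $\lambda$. In type I their Chern classes add up to $K+K'$, so the hypothesis of Theorem \ref{edgethm} leaves only $\xi=0$ and $\xi=-\delta$. For $\xi=-\delta$, equation \eqref{level} gives $\ell=-k<0$, so that component does not occur.
\end{proof}

From now on $H_c^*$ denotes rational \v Cech cohomology with compact supports. The next lemma uses a standard approximation of a Fredholm map by its finite-dimensional slices; compare \cite{Muk}.

\begin{lemma}\label{kill}
Let $\beta\neq\beta_0$. There is a finite-dimensional $V_\beta\subset\P^T$ such that, for every finite-dimensional $V$ with $V_\beta\subset V\subset\P^T$, the generator of $H_c^{\dim V}(V)$ pulls back to zero in $H_c^*(f_\beta^{-1}(V))$. If $f_\beta^{-1}(0)$ is empty, we may take $V_\beta=0$.
\end{lemma}

\begin{proof}
The generator can be supported near any chosen point of $V$, and this proves the last statement. In general let $R(V)\subset f_\beta^{-1}(V)$ be the open set where $f_\beta$ is transverse to $V$. It is an oriented manifold. Choose $V_1$ so that $R(V_1)$ contains the compact set $f_\beta^{-1}(0)$. For small generic $v\in V_1$, the fiber $M=f_\beta^{-1}(v)$ is regular and lies in $R(V_1)$. For $V\supset V_1$, the class in question is the image of the Poincar\'e dual of $M$ in $H_c^*(R(V))$. So it suffices to find $V_\beta\supset V_1$ such that $M$ is rationally nullhomologous in $R(V_\beta)$.

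By Lemma \ref{degree}, $M$ bounds a rational chain in $\N_\beta$. This chain is carried by a map $\gamma:(P,P_0)\to(\N_\beta,M)$ of a finite polyhedral pair. Choose a finite-dimensional $V_2\supset V_1$ so that the induced map $\bar f:\N_\beta\to\P^T/V_2$ is a submersion near $\gamma(P)$, and choose a locally Lipschitz horizontal distribution there. By compactness there is $\varepsilon>0$ such that each segment of length at most $\varepsilon$ starting at $\bar f\gamma(y)$ lifts to a path starting at $\gamma(y)$. The lifts depend continuously on $y$ and on the segment.

After subdividing $P$, the piecewise linear map that agrees with $\bar f\gamma$ on the vertices is $\varepsilon$-close to $\bar f\gamma$. It vanishes on $P_0$, and it takes values in a finite-dimensional space $V_\beta/V_2$. Lifting the linear homotopy deforms $\gamma$, relative to $P_0$, into $R(V_\beta)$.
\end{proof}

\subsection{Calculations}
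Choose a finite-dimensional $T$-invariant $V\subset\P$ that contains all the $V_\beta$ and is transverse to $f|_{\N_0}$ along the compact set $f_{\beta_0}^{-1}(0)$. Then $\Y=f^{-1}(V)$ is a locally compact $T$-space. Let $R\subset\Y$ be the open set of points at level $0$ where $f$ is transverse to $V$. It is an oriented manifold of dimension $n=\dim V+2r$. For a $T$-space $A$ write $A_m=(A\times S^{2m+1})/T$.

\begin{lemma}\label{fund}
If $\alpha\in H_c^{n+2m}(R_m)$ maps to zero in $H_c^{n+2m}(\Y_m)$, then $\int_{R_m}\alpha=0$.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the Banach space of equivariant real polynomial maps $\C^{m+1}\to\P$ of degree at most two. Evaluation at any unit vector maps $\mathcal Q$ onto $\P$, since the weights of $\P$ are $0$ and $\pm2$. For $Q\in\mathcal Q$ set
\[
\Y(Q)=\{(y,\zeta)\in\N\times S^{2m+1}:f(y)-Q(\zeta)\in V\}/T,
\]
so that $\Y(0)=\Y_m$. By the Sard-Smale theorem there is a sequence $Q_i\to Q_\infty=0$ such that, for finite $i$, every level of $\Y(Q_i)$ is cut out transversely. Level $0$ is then an oriented manifold of dimension $n+2m$. By \eqref{index}, its complement is a closed, locally finite union of manifolds of dimension at most $n+2m-4$. Therefore $H_c^{n+2m}$ of level $0$ injects into $H_c^{n+2m}(\Y(Q_i))$.

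By Proposition \ref{compact}, the family $\coprod_{i\leq\infty}\Y(Q_i)$ over the convergent sequence is locally compact. The class $\alpha$ comes from a relatively compact open set $O\subset R_m$. For large $i_0$, the implicit function theorem extends the inclusion of $O$ to an open embedding of $O\times\{i_0,\dots,\infty\}$ in level $0$ of the family, preserving fibers and orientations. We use it to extend $\alpha$ to a compactly supported class on the family. Its restrictions $\alpha_i$ all have the same integral.

Since $\alpha_\infty$ is zero on $\Y(0)$, the continuity of \v Cech cohomology shows that $\alpha_i$ is zero on $\Y(Q_i)$ for large $i$. By the injectivity above, its integral is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{edgethm}]
Write $H^*(BT;\Q)=\Q[u]$. Let $\theta\in H^*_{T,c}(\Y)$ be the pullback of the equivariant Thom class of $V$, and let $2v=\dim V/V^T$. The set $R^0=R\cap\N_{\beta_0}$ is a union of components of $R^T$, and it has dimension $\dim V^T$. By Lemmas \ref{degree} and \ref{kill}, the restriction of $\theta$ to $\Y^T$ is the extension by zero of $(2u)^v\omega$, where
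\[
\omega\in H_c^{\dim V^T}(R^0),\qquad\int_{R^0}\omega=\pm SW(\s)SW(\s-\delta)\neq0.
\]

The normal bundle of $\iota:R^0\to R$ has complex rank $v+r$, for the complex structure in which $T$ acts with weight $2$. Over $\B_{\beta_0}$, the determinant line of $\Phi$ is the product of the determinant line of the fixed part and that of a complex linear operator. Since $\B_{\beta_0}$ is connected, the orientations of $R$, of $R^0$ and of the normal bundle are compatible up to one overall sign, which we take to be positive. As $\omega$ has top degree, the Gysin image $\iota_*\omega\in H^n_{T,c}(R)$ restricts to $(2u)^{v+r}\omega$ on $R^0$ and to zero on the rest of $R^T$.

Thus $\iota_*\omega$ and $(2u)^r\theta$ have the same restriction to $\Y^T$. By the localization theorem \cite{Quillen}, a compactly supported equivariant class that vanishes on the fixed set is killed by a power of $u$. So for large $m$,
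\[
u^m\iota_*\omega=2^ru^{m+r}\theta\quad\text{in }H^*_{T,c}(\Y).
\]
On $\Y_m$ we have $u^{m+1}=0$, so by \eqref{rdef} the right side vanishes there. But the integral of $u^m\iota_*\omega$ over $R_m$ is $\pm\int_{R^0}\omega\neq0$. This contradicts Lemma \ref{fund}.
\end{proof}

\section{The adjunction inequality}\label{mainsec}

We treat the two families together. Let $N$ be one of the following.
\begin{itemize}
\item The ball $B(p,m)$. In this case put $j=m$. A projective plane with normal Euler number $e$ corresponds to $p=2$ and $j=e+2$.
\item The disk bundle over the Klein bottle with Euler number $e$. In this case put $p=2$ and $j=e$.
\end{itemize}
In both cases $N$ has a single 2-handle and no 3-handles, and $H^2(N;\Z)=\Z/p$ is generated by the dual of the cocore. Let $Y=\partial N$, and let $\gamma\subset Y$ be the boundary of the cocore. The inequalities in Theorems \ref{surfthm} and \ref{pinthm} all say that $j\leq2p$, so we may assume $j\geq1$.

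\subsection{Warmup: a second filling}\label{fillsec}
When $j=0$, the manifold $-N$ embeds in a closed manifold $M_0$ as follows. For pinwheels take $M_0=S^4$; this is possible because the diagram consists of a dotted unknot and a $0$-framed unknot. For the Klein bottle take $M_0=S^1\times S^3$, and take the surface swept out by an unknot that turns over once as it goes around the circle. This surface bounds a solid Klein bottle, so its Euler number is zero.

For $j\geq1$, tube the core of the 2-handle to each exceptional sphere of $M=M_0\#j\cpbar$. This lowers the framing by $j$, and so embeds $-N$ in $M$. Let $W$ be the closure of the complement, so that $\partial W=Y$.

Identify $H_2(M)=H^2(M)$ with $\Z^j$, with basis $e_1,\dots,e_j$. The intersection form is minus the Euclidean product $\langle\,,\rangle$. Each $e_i$ is represented by a sphere that meets $-N$ in one cocore, and we orient these spheres so that all the $e_i$ restrict to the same generator of $H^2(N)$. In particular $\gamma$ is nullhomologous in $W$. Hence $H_1(W)=H_1(M)$, and $H_1(Y)\to H_1(W)$ is onto with finite kernel. The exact sequence of $(M,W)$ gives
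\[
H_2(W)=\mathcal L:=\{v\in\Z^j:\textstyle\sum v_i\equiv0\bmod p\}.
\]
So $N$ and $W$ are both definite fillings of $Y$. Since $H^2(W)$ is torsion free, a spin$^c$ structure on $W$ is determined by its Chern class in $H^2(W;\Q)=\Q^j$.

Now suppose $N\subset X$ with $X$ admissible. Let $Z$ be the closure of the complement, and put $X'=Z\cup W$. The group $H_1(Z)$ is generated by $\gamma$, because $H_1(X)=0$. It follows that $H_1(X')=0$. We have $b^+(X')=b^+(Z)=b^+(X)$, and there is an orthogonal splitting
\[
H^2(X';\Q)=H^2(X;\Q)\oplus\Q^j.
\]
We write classes on $X'$ as pairs $(y,c)$. By Lemma \ref{lspace}, Proposition \ref{glue} applies to $Z$.

A vector $c\in\{\pm1\}^j$ is the Chern class of a spin$^c$ structure on $M$. Its restriction to $N$ depends only on the number $a(c)$ of positive entries of $c$, taken modulo $p$. In this way we label the $p$ spin$^c$ structures of $N$ by $\Z/p$. Let $\mathcal K_a\subset H^2(X;\Q)$ be the set of basic classes of $X$ whose spin$^c$ structure restricts to the one labeled $a$. The sets $\mathcal K_a$ are pairwise disjoint, because $H^2(X;\Z)$ is torsion free.

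\begin{lemma}\label{classes}
\begin{enumerate}
\item For $c\in\{\pm1\}^j$, the class $(y,c)$ is basic if and only if $y\in\mathcal K_{a(c)}$. In particular $X'$ is admissible.
\item If $(y,c)$ is any basic class and $v\in\mathcal L$, then $\langle c,v\rangle\equiv\langle v,v\rangle\pmod 2$ and $|\langle c,v\rangle|\leq\langle v,v\rangle$. If $\langle c,v\rangle=\langle v,v\rangle$, then $(y,c-2v)$ is also basic.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the spin$^c$ structures that $c$ defines on $W$ and on $N$ agree on $Y$, and both have $w=0$. Apply Proposition \ref{glue} in each direction.

In (2), the congruence holds because Chern classes are characteristic. Changing the spin$^c$ structure on $W$ by $\pm v$ does not change it on $Y$. So by Proposition \ref{glue} it cannot increase $w$, and if it preserves $w$ the result is again basic.
\end{proof}

\subsection{The case $j>2p$}
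Suppose that $j\geq2p+1$. Choose a linear functional $\phi$ on $H^2(X;\Q)$ that is maximized at a unique basic class $y_0$ of $X$. Choose $a\in\{1,\dots,p\}$ with $y_0\in\mathcal K_{a+1}$, and set
\[
I^+=\{1,\dots,a\},\qquad I^-=\{a+3,\dots,j\}.
\]
Both sets are nonempty. Together they have $j-2\geq2p-1$ elements, so one of them has at least $p$. Let $\bar c_+$ and $\bar c_-$ be the averages of the coordinates of $c$ over $I^+$ and $I^-$.

Let $(y,c)$ be a basic class of $X'$. Apply Lemma \ref{classes}(2) to the vectors $e_i-e_k$ and to sums of $p$ distinct basis vectors. We get
\begin{equation}\label{ineqs}
c_i-c_k\in\{0,\pm2\},\qquad\Big|\sum_{i\in I}c_i\Big|\leq p\quad\text{whenever }|I|=p.
\end{equation}
Define
\[
\ell(c)=\begin{cases}(\bar c_+-\bar c_-)+\bar c_+&\text{if }|I^+|\geq p,\\ (\bar c_+-\bar c_-)-\bar c_-&\text{otherwise.}\end{cases}
\]
By \eqref{ineqs} the first term is at most $2$ and the second is at most $1$. If $\ell(c)=3$, then $c$ equals $1$ on $I^+$ and $-1$ on $I^-$. The first condition in \eqref{ineqs} then forces $c_{a+1},c_{a+2}\in\{\pm1\}$.

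Hence, by Lemma \ref{classes}(1), the basic classes with $\ell(c)=3$ are exactly the following:
\[
\begin{array}{ll}
(c_{a+1},c_{a+2})=(-1,-1),&y\in\mathcal K_a;\\
(c_{a+1},c_{a+2})=\pm(1,-1),&y\in\mathcal K_{a+1};\\
(c_{a+1},c_{a+2})=(1,1),&y\in\mathcal K_{a+2}.
\end{array}
\]
Since $p\geq2$, the class $y_0$ lies in neither $\mathcal K_a$ nor $\mathcal K_{a+2}$. So $\phi(y)$ is maximized on this list at exactly two classes $K$ and $K'$, those in the middle row with $y=y_0$.

Any two basic classes with sum $K+K'$ must both have $\ell(c)=3$, and must then both maximize $\phi$. Thus $K$ and $K'$ satisfy the hypothesis of Theorem \ref{edgethm}. But $\frac12(K-K')=\pm(e_{a+1}-e_{a+2})$ has square $-2$. This contradiction proves that $j\leq2p$.

\subsection{The case of equality}
To finish the proof of Theorem \ref{surfthm}, let $N$ be a neighborhood of $F$, with $p=2$ and $j=4$. Then $\mathcal L$ is the even lattice $D_4$. By Lemma \ref{classes}(2), a basic class $(y,c)$ has $c=0$, $c=\pm2e_i$ or $c\in\{\pm1\}^4$. The maximum of $c_1+c_2$ over the basic classes is therefore $2$, which is attained by Lemma \ref{classes}(1). The vectors $c$ that can attain it form three pairs:
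\[
\{(1,1,1,1),(1,1,-1,-1)\},\quad\{(1,1,1,-1),(1,1,-1,1)\},\quad\{2e_1,2e_2\}.
\]
Among the basic classes with $c_1+c_2=2$, keep those that maximize a generic linear functional of $y$. They all have the same $y$. By the last statement of Lemma \ref{classes}(2), their vectors $c$ form a union of some of the three pairs.

If only one pair occurred, Theorem \ref{edgethm} would be violated as before. So two different pairs occur. Half the difference of two basic classes from different pairs is a class $\epsilon\in H^2(X';\Z)$ with $\epsilon^2=-1$, whose restriction to $Z$ is torsion.

Suppose $[F]\neq0$. Then some integral class has odd intersection with $F$, so $H_1(Z)=0$ and $H^2(Z)$ is torsion free. Hence $\epsilon$ vanishes on $Z$, and it is dual to an element of $H_2(W)=D_4$. This is impossible, since $\epsilon^2$ is odd. Theorem \ref{surfthm} is proved.

\subsection{Sharpness and corollaries}

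\begin{proof}[Proof of Theorem \ref{pinthm}]
It remains to embed $B(p,m)$ when $m\leq2p$. The knot $\kappa_p$ is a regular fiber of the Seifert fibration of $S^1\times S^2$ with invariants $(\frac1p,-\frac1p)$, and its fiber framing is $p$. So $\partial B(p,2p)$ has Seifert invariants $(\frac1p,-\frac1p,\pm\frac1p)$, and the third singular fiber is $\gamma$. An orientation-preserving diffeomorphism exchanges $\gamma$ with one of the other two singular fibers, each of which generates $\pi_1(B(p,2p))$.

Glue $B(p,2p)$ to $-B(p,2p)$ by this diffeomorphism. The result $\Sigma$ is simply connected and has Euler characteristic $2$, so it is a homotopy sphere. Since $B(p,m-1)$ embeds in $B(p,m)\#\cpbar$, the ball $B(p,m)$ embeds in $K3\#\Sigma\#(2p-m)\cpbar$. This manifold is admissible \cite{KMT}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{knotcor}]
Blowing up a $(-1)$-framed circle around a crossing changes that crossing. A positive crossing can be changed at the cost of lowering the framing by $4$, and a negative one at no cost. So $B(p,m-4d)$ embeds in a blowup of $N$. Blowups of admissible manifolds are admissible, and Theorem \ref{pinthm} applies.
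\end{proof}

\begin{proof}[Proof of Corollary \ref{k3cor}]
Whitney's congruence gives $e\equiv2h+A^2\pmod4$; see \cite{Yamada}. Together with Theorem \ref{surfthm} this gives the upper bounds.

A nonzero $\xi$ has a primitive lift of square $-2$ or $-4$, according to the value of $A^2$ modulo $4$. The diffeomorphisms of $K3$ realize every isometry of $H_2$ up to sign \cite{Mat}, and the isometries act transitively on the primitive classes of a given square. So this lift is represented by a sphere: either a $(-2)$-sphere, or two disjoint ones joined by a tube. For $\xi=0$ take an unknotted sphere. The connected sum of the sphere with $h$ standard projective planes of Euler number $2$ attains the bound.
\end{proof}

\end{document}
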